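\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lt}{\widetilde{\mathcal{L}}_{\alpha}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\crw}{\operatorname{cr}}

\begin{document}

\title{INTERACTING BROWNIAN LOOPS\\ AND RENORMALIZATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, at every intensity, the renormalized powers of the occupation
field of Brownian loops define Gibbs measures: all powers in dimension two,
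and the square on the three dimensional torus.
\end{abstract}

\section{Introduction}

This paper is about using the renormalized self intersection local times of a
Poissonian ensemble of Brownian loops as interactions. The ensembles
$\mathcal{L}_{\alpha}$ go back to Symanzik \cite{Sym} and were defined in
\cite{LW}. Le Jan \cite{LJ} proved that in dimension two, for any intensity
$\alpha>0$, the renormalized powers of their occupation field converge in
$L^{2}$. They are Wick powers of a free field with $2\alpha$ components when
$2\alpha$ is an integer. In dimension three his construction stops at the first
power, as the variance of the square diverges. His final remarks raise the
question of exponential moments and of local interactions. Later, renormalized
powers were defined for L\'evy processes in dimensions one and two in
\cite{LMR}, where their moments, chaos decomposition and martingale property in
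$\alpha$ can be found. They were related to multiplicative chaos in \cite{JLQ}.

We construct the interactions for all $\alpha>0$, in both dimensions. In
dimension two, we show that the exponentials of Le Jan's approximations converge
in every $L^{p}$ (theorem \ref{two}). This is a short consequence of the
martingale idea of \cite{LMR} and of Nelson's argument (see \cite{Sim}).

Our main result, theorem \ref{three}, extends the renormalization of the square
to dimension three. On the torus, for every intensity $\alpha>0$ and every
coupling constant $\lambda>0$, the Gibbs measures defined by the approximate
square converge, provided the killing rate is increased by
$\lambda^{2}\frac{\alpha+1}{2\pi^{2}}\log\frac{1}{\eps}$. The limit is singular
with respect to the Poissonian ensemble. Together, the two theorems cover the
powers which are superrenormalizable in dimensions two and three.

When $2\alpha$ is an integer, the three dimensional model is a form of the
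$\phi_{3}^{4}$ theory, for which we refer to \cite{GJ}, \cite{Ben}, \cite{BFS}
and \cite{BG}. The formal limit $\alpha=0$ corresponds to the polymer measure of
\cite{West} and \cite{Bolt}. Interacting loop ensembles on a lattice are studied
in \cite{FKSS}. We know of no construction in the three dimensional continuum
for the other values of $\alpha$. The free field is then unavailable, and
reflection positivity can fail even without interaction \cite{LJ2}.

We therefore work with the loops themselves. The expansion in cumulants up to
order three, scale after scale, is inspired by \cite{Ben}. The auxiliary measure
of the last section is an analogue of the drift measure of \cite{BG}, and the
repulsion is used through superstability, in the sense of \cite{Rue}. The main
new step is proposition \ref{step}. Overcrowded cubes are emptied and charged a
fixed price, and the bounded potentials so obtained satisfy an inequality which
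passes from each scale to the next.

\section{Occupation fields}

We consider Brownian motion, with generator $\frac12\Delta$, either killed at
the boundary of a bounded planar domain, or killed at rate $1$ on
$\mathbb{T}=\mathbb{R}^{3}/\mathbb{Z}^{3}$. Its Green function is $G$. The
measure on based loops is $\mu$. On the torus,
\[
\mu=\int_{\mathbb{T}}dx\int_{0}^{\infty}\frac{e^{-t}}{t}\,\PP_{t}^{x,x}\,dt,
\]
where $\PP_{t}^{x,x}$ is the bridge measure, whose mass is the value $p_{t}(0)$
of the heat kernel. The Poisson process of intensity $\alpha\mu$ is
$\mathcal{L}_{\alpha}$, with law $\PP$. The occupation measure of a path
$\gamma$ is $\widehat{\gamma}$, and $\Lt$ is the compensated sum of the
$\widehat{l}$, $l\in\mathcal{L}_{\alpha}$.

We use the following facts from \cite{LJ}, whose proofs are the same on the
torus. For bounded $g\geq0$ and $k\geq2$,
\begin{equation}
\mu(\langle\widehat{l},g\rangle^{k})=(k-1)!\operatorname{Tr}((Gg)^{k})
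\leq(k-1)!\Big(\iint g(x)G(x,y)^{2}g(y)\,dxdy\Big)^{k/2}. \label{mom}
\end{equation}
The cumulants of $\langle\Lt,g\rangle$ are $\alpha$ times these moments. If
$\chi$ is a positive measure with $\iint G^{2}d\chi d\chi<\infty$, and the
$\theta_{i}$ are the eigenvalues of $G$ on $L^{2}(\chi)$, then for $s\geq0$
\begin{equation}
\log\E e^{-s\langle\Lt,\chi\rangle}
=\alpha\sum_{i}(s\theta_{i}-\log(1+s\theta_{i})). \label{det}
\end{equation}
If $2\alpha$ is an integer, $\Lt$ has the law of half the sum of the Wick
squares of $2\alpha$ independent free fields. Powers are renormalized with the
polynomials given by
\[
\sum_{k}t^{k}Q_{k}^{\alpha,\sigma}(u)=(1+\sigma t)^{-\alpha}
\exp\frac{t(u+\alpha\sigma)}{1+\sigma t}.
\]
In particular $Q_{2}^{\alpha,\sigma}(u)=\frac12(u^{2}-2\sigma u-\alpha\sigma^{2})$.

Throughout, $C$ and $c$ are positive constants which may change from line to
line. They may depend on the parameters of the model, but never on the cutoff
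$\eps$, on the scale, or on the configuration of loops.

\section{Renormalized powers in dimension two}

\begin{lemma}
\label{hyp}Let $F$ be a polynomial of degree $k$ in finitely many variables
$\langle\Lt,\chi_{i}\rangle$, and $\alpha'=\lceil2\alpha\rceil/2$. For $p\geq2$,
$\|F\|_{p}\leq(p-1)^{k}(\alpha'/\alpha)^{k/2}\|F\|_{2}$.
\end{lemma}

\begin{proof}
Obtain $\mathcal{L}_{\alpha'}$ by adding to $\mathcal{L}_{\alpha}$ an
independent ensemble. Averaging over the latter acts on polynomials as the
identity plus an operator which lowers the degree. Hence
$F=\E(F'|\mathcal{L}_{\alpha})$ for a polynomial $F'$ of degree $k$ in the
$\langle\widetilde{\mathcal{L}}_{\alpha'},\chi_{i}\rangle$. The Poisson chaos
expansion of $F'$ stops at order $k$, and the conditioning multiplies the
squared norm of its $i$-th term by $(\alpha/\alpha')^{i}$. So
$\|F'\|_{2}\leq(\alpha'/\alpha)^{k/2}\|F\|_{2}$. As $F'$ has the law of a
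Gaussian polynomial of degree at most $2k$, hypercontractivity gives
$\|F\|_{p}\leq\|F'\|_{p}\leq(p-1)^{k}\|F'\|_{2}$.
\end{proof}

Let $\pi_{\eps}^{x}$ be the uniform probability on the circle of radius $\eps$
around $x$, and $\sigma_{\eps}^{x}=\iint G\,d\pi_{\eps}^{x}d\pi_{\eps}^{x}$.
For $f$ continuous with compact support in the domain, set
\[
V_{\eps}=\int f(x)\sum_{i=1}^{k}a_{i}Q_{i}^{\alpha,\sigma_{\eps}^{x}}
(\langle\Lt,\pi_{\eps}^{x}\rangle)\,dx.
\]
The proof of the convergence theorem in the last section of \cite{LJ} shows that
$\|V_{\eps}-V_{\eps'}\|_{2}^{2}\leq C\sqrt{\eps}\,|\log\eps|^{C}$ for small
$\eps\leq\eps'\leq2\eps$. Denote the limit by $V_{0}$.

\begin{theorem}
\label{two}For all $\alpha>0$ and $p\geq2$,
$\|V_{\eps}-V_{0}\|_{p}\leq Cp^{k}\eps^{1/5}$. If $f\geq0$ and $a_{k}>0$, then
$e^{-V_{\eps}}$ converges to $e^{-V_{0}}$ in $L^{p}$ for every finite $p$.
\end{theorem}

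\begin{proof}
The first assertion follows from lemma \ref{hyp}. Up to a smooth kernel, $G$ is
$-\frac1\pi\log|y-z|$, whose eigenvalues on $L^{2}(\pi_{\eps}^{x})$ are
$\frac1\pi|\log\eps|$ and $\frac{1}{2\pi|m|}$, $m\in\mathbb{Z}\setminus\{0\}$.
So for $1<\rho\leq2$, (\ref{det}) is at most $C_{\rho}(s|\log\eps|)^{\rho}$.
Taking $\rho=\frac{2k}{2k-1}$, we get
\[
\PP(\langle\Lt,\pi_{\eps}^{x}\rangle<-t|\log\eps|)\leq e^{-ct^{2k}}.
\]
The polynomial in $V_{\eps}$ is bounded below by $-C(|\log\eps|^{k}+u_{-}^{k})$.
By Jensen's inequality, $\E e^{-qV_{\eps}}\leq\exp(C_{q}|\log\eps|^{2k})$ for all
$q>0$. For large $t$, take $\delta=\max(\eps,t^{-15k})$ and use the first
assertion with $p=t^{2}$:
\[
\PP(V_{\eps}<-t)\leq\PP(V_{\delta}<1-t)+\PP(|V_{\eps}-V_{\delta}|>1)
\leq e^{-qt+C_{q}(\log t)^{2k}}+e^{-t^{2}}.
\]
Thus $e^{-V_{\eps}}$ is bounded in every $L^{p}$, and the result follows.
\end{proof}

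\section{The renormalized square in dimension three}

\subsection{The Gibbs measures}

From now on we work on $\mathbb{T}$, and $\eps$ is often omitted from the
notation. Let $\eta$ be a smooth even probability density supported in the unit
ball, and set
\[
\eta_{\eps}=\eps^{-3}\eta(\cdot/\eps),\quad w=\eta_{\eps}*\eta_{\eps},\quad
\sigma=\int wG,\quad X(x)=\langle\Lt,\eta_{\eps}(\cdot-x)\rangle.
\]
Let $V$ be $\int Q_{2}^{\alpha,\sigma}(X(x))\,dx$ minus its mean. For
$\lambda>0$ and a bounded Borel function $f$, of any sign, set
\[
H=\lambda V+\int(\lambda^{2}\beta_{\eps}+f)X\,dx,\qquad
\beta_{\eps}=\frac{\alpha+1}{2\pi^{2}}\log\frac1\eps.
\]
As $H$ is bounded below, we can define $Z_{\eps}(f)=\E e^{-H}$ and
$\nu_{\eps}^{f}=Z_{\eps}(f)^{-1}e^{-H}\PP$.

For $j\geq0$ set $\tau_{j}=2^{-j}$ and $\ell_{j}=\sqrt{\tau_{j}}$. Cut each path
of duration $t\geq\tau_{j}$ at the positive multiples of $\tau_{j}$ not exceeding
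$t-\tau_{j}$. The last piece has a duration in $[\tau_{j},2\tau_{j})$ and the
others have duration $\tau_{j}$. To a piece we attach a \emph{bond of generation
$j$}. This is the triple $b=(x_{b},y_{b},t_{b})$ formed by its starting point,
the displacement of its lift to $\mathbb{R}^{3}$, and its duration. Let
$\mathcal{F}_{j}$ be generated by the loops of duration at least $\tau_{j}$,
each one reduced to its sequence of bonds. These $\sigma$-fields increase, and
together they determine the ensemble.

\begin{theorem}
\label{three}Let $\alpha>0$, $\lambda>0$, and let $f$ be bounded. As
$\eps\to0$:
\begin{enumerate}
\item[a)] The measures $\nu_{\eps}^{f}$ converge to the law $\nu^{f}$ of an
ensemble of continuous loops. The convergence holds in total variation on each
$\mathcal{F}_{j}$, and the set of loops longer than any given $t>0$ converges in
law for the uniform topology. Changing $\eta$ only amounts to adding a constant
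to $f$.
\item[b)] The Laplace transform $Z_{\eps}(f)/Z_{\eps}(0)$ of the occupation
field $X$ under $\nu_{\eps}^{0}$ has a finite positive limit.
\item[c)] The measure $\nu^{f}$ is singular with respect to $\PP$.
\end{enumerate}
\end{theorem}

The proof occupies the rest of the paper.

\subsection{Bonds and their descendants}

For a bond of generation $j$, set $u_{b}=|y_{b}|/\ell_{j}$. A \emph{$j$-cube} is
a dyadic cube of side $2^{-\lfloor j/2\rfloor}$, and $b$ is said to lie in it if
$x_{b}$ does. A \emph{configuration} is a finite multiset of bonds of one
generation, identified with its counting measure. The configuration of
generation $j$ defined by the paths is denoted $\omega_{j}$.

For any configuration $\omega$ of generation $j$, let $\PP_{\omega}$ be the law
of independent Brownian bridges $\gamma_{b}$, $b\in\omega$, together with an
independent copy of the loops of $\mathcal{L}_{\alpha}$ shorter than $\tau_{j}$.
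Under $\PP_{\omega}$ we define $\Lt$ as the compensated sum over these loops,
plus $\sum_{b}\widehat{\gamma}_{b}-\bar{\rho}_{j}\,dx$, where
\[
\bar{\rho}_{j}=\alpha\int_{\tau_{j}}^{\infty}e^{-t}p_{t}(0)\,dt\leq C/\ell_{j}.
\]
Then $\PP_{\omega_{j}}$ describes the conditional law given $\mathcal{F}_{j}$,
and $(\omega_{j})$ is a branching chain with immigration. Each bond has two or
three children. For $j\geq1$, the loops with duration in $[\tau_{j},2\tau_{j})$
form a Poisson process of new bonds. Its intensity $\iota_{j}$ is translation
invariant, and $\int e^{Cu}d\iota_{j}\leq C'\ell_{j}^{-3}$ for any $C$. Joint
cumulants under $\PP_{\omega}$ are denoted $\kappa_{\omega}$.

For a $j$-cube $B$, let $\#_{B}$ be the number of bonds of $\omega_{j}$ in $B$.
Given any positive constants $C_{0},c_{0}$, set also
\[
\Sigma_{B}=\sum_{b\in\omega_{j}}\exp(C_{0}u_{b}-c_{0}\,d(x_{b},B)/\ell_{j}).
\]

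\begin{lemma}
\label{vis}Let $a$ be a bond of generation $i\leq j$, and $L=\ell_{i}/\ell_{j}$.
Count only the descendants of $a$ in $\#_{B}$ and $\Sigma_{B}$.
\begin{enumerate}
\item[i)] For some $c>0$, $\E_{a}(e^{c\#_{B}}-1)\leq C\,\E_{a}\#_{B}$.
\item[ii)] For each integer $m\geq1$, $h(B)=\E_{a}\Sigma_{B}^{m}$ satisfies
\[
\sup_{B}h(B)+L^{-2}\sum_{B}h(B)+L^{-1}\sum_{B}h(B)^{2}\leq Ce^{Cu_{a}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_{0},\dots,b_{K-1}$ be the descendants, with $L^{2}\leq K<2L^{2}$. For
$k<k'$, given the path up to time $k\tau_{j}$, the lift of $x_{b_{k'}}$ is
Gaussian with variance at least $\frac12\tau_{j}\min(k'-k,K-k')$. So $b_{k'}$
lies in $B$ with conditional probability at most
$C((k'-k)^{-3/2}+(K-k')^{-3/2})$, which has a bounded sum over $k'$. Hence
$\E_{a}\binom{\#_{B}}{m}\leq C^{m-1}\E_{a}\#_{B}$, and i) follows.

For ii), note that, with sums over the bonds in $B$,
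\[
\Big(\sum e^{C_{0}u_{b}}\Big)^{m}\leq\#_{B}^{m-1}\sum e^{mC_{0}u_{b}}
\leq\#_{B}^{2m-1}+\sum e^{2mC_{0}u_{b}}.
\]
By i), the expectation is at most $C\sum_{k}h_{k}(B)$, where
$h_{k}(B)=\E_{a}(e^{2mC_{0}u_{b_{k}}};x_{b_{k}}\in B)$. Clearly
$\sum_{B}h_{k}(B)\leq Ce^{Cu_{a}}$. Conditioning on $y_{b_{k}}$ gives
$h_{k}(B)\leq Ce^{Cu_{a}}d_{k}^{-3/2}$, with $d_{k}=\min(k+1,K-k)$. The
$\ell^{2}$ norm of $h_{k}$ is thus at most $Ce^{Cu_{a}}d_{k}^{-3/4}$. Summing
over $k$ gives the three bounds for the sum restricted to $B$. They pass to
$\Sigma_{B}$ by Jensen's inequality, as the weights
$e^{-c_{0}d(B',B)/\ell_{j}}$ have bounded row and column sums.
\end{proof}

By translation invariance, we deduce that for $1\leq i\leq j$
\begin{equation}
\int\E_{a}(\Sigma_{B}^{m})\,\iota_{i}(da)\leq
C\ell_{i}^{-3}\ell_{j}^{3}L^{2}=C\ell_{j}/\ell_{i}. \label{new}
\end{equation}
This bounds the cumulants of the contribution to $\Sigma_{B}$ of the loops with
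duration in $[\tau_{i},2\tau_{i})$. A loop of duration $t\geq1$ has at most $t$
bonds of generation $0$ and carries the weight $e^{-t}$. So by H\"older's
inequality these loops obey the same bound with $i=0$. In particular, the
moments of $\Sigma_{B}$ under $\PP$ are bounded uniformly in $j$.

\section{Polynomials and cumulants}

\subsection{Power counting}

A \emph{polynomial} is a function of a configuration of the form
\[
F(\omega)=F(\emptyset)+\sum_{k=1}^{m}\langle g_{k},\omega^{\otimes k}\rangle,
\]
with symmetric kernels $g_{k}$. For configurations of generation $j$, we write
$F=\OO_{j}(\theta)$ if
\[
|g_{k}(b_{1},\dots,b_{k})|\leq C\theta\exp\Big(C\sum_{s}u_{b_{s}}
-c\diam(x_{b_{1}},\dots,x_{b_{k}})/\ell_{j}\Big),
\]
with $m,C,c$ independent of $\eps$ and of the generations involved.
\emph{Nothing is required of the constant term.} By inclusion and exclusion,
sums over distinct bonds define the same class.

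We say that $F$, depending on $\eps$, \emph{converges} if
$F(\omega)-F(\emptyset)$ has a limit for every $\omega$. The kernels then
converge, since they can be recovered by finite differences. By dominated
convergence, the operations in the next two lemmas preserve convergence. We
define $J$ by $\ell_{J+1}<\eps\leq\ell_{J}$.

\begin{lemma}
\label{cum}Let $q\leq3$.
\begin{enumerate}
\item[i)] If $F_{1},\dots,F_{q}$ are $\OO_{j+1}(1)$, then
$\kappa_{\omega}(F_{1}(\omega_{j+1}),\dots,F_{q}(\omega_{j+1}))=\OO_{j}(1)$.
\item[ii)] If $F_{s}=\eps^{-3}\int g_{s}(\eps X)^{k_{s}}dx$, with $|g_{s}|\leq1$
and $k_{s}\in\{1,2\}$, then $\kappa_{\omega}(F_{1},\dots,F_{q})=\OO_{J}(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the formula of \cite{LS}, the joint cumulant of $q$ products is a sum over
those partitions of all the factors which connect the $q$ products. Each term
is the product of the cumulants of the blocks.

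In i), the factors are copies of the random measure $\omega_{j+1}$. By
independence, the cumulant measure of a block is the sum of $\iota_{j+1}$,
placed on the diagonal, and of one term for each $b\in\omega$, coming from its
children $b'$. The total variation of this term integrates
$\exp(C\sum(u_{b'}+|x_{b'}-x_{b}|/\ell_{j}))$ to at most $C'e^{C'u_{b}}$.
Expanding, we get a polynomial whose arguments are the bonds $b$. As the
partition is connecting, the diameter of all the points involved is at most the
sum of the diameters of the $q$ tuples plus $2\sum|x_{b'}-x_{b}|$. This gives an
exponential decay in the total diameter. In a non constant term, part of this
decay bounds each integration against $\iota_{j+1}$ by a constant.

In ii), the cumulant of $\eps X(x_{1}),\dots,\eps X(x_{m})$ again contains one
term for each $b\in\omega$. The contribution of $\gamma_{b}$ to $\eps X(x)$ is
bounded, and vanishes unless $\gamma_{b}$ comes within $\eps$ of $x$. So this
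term is at most $C\exp(Cu_{b}-\sum_{i}|x_{i}-x_{b}|/\eps)$ in absolute value.
The remaining term is $-\eps\bar{\rho}_{J}=O(1)$ if $m=1$. If $m\geq2$ it comes
from the small loops, and is at most
\[
Ce^{-\diam(x_{i})/\eps}\,\eps^{3}\int_{0}^{\tau_{J}}(t/\eps^{2})^{m}t^{-5/2}dt
\leq Ce^{-\diam(x_{i})/\eps}.
\]
We conclude as before, integrating against $\eps^{-3}dx$.
\end{proof}

Over many generations, the dominant term is a multiple of the total duration
$T(\omega)=\sum_{b\in\omega}t_{b}$.

\begin{lemma}
\label{pow}Let $F=\OO_{j}(1)$, $i\leq j$ and $L=\ell_{i}/\ell_{j}$. For $\omega$
of generation $i$, $\E_{\omega}F(\omega_{j})=\OO_{i}(L^{2})$. If $F$ is
translation invariant, then
\[
\E_{\omega}F(\omega_{j})=m(F)\,T(\omega)/\tau_{j}+\OO_{i}(L^{2-\delta}),
\]
where $m(F)$ is bounded and independent of $i$, and $\delta>0$ depends only on
the degree.
\end{lemma}

\begin{proof}
First average over the loops with duration in $[\tau_{j},\tau_{i})$. This gives
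a polynomial $F^{(i)}$ in the descendants of $\omega$. In each of its kernels,
the sum over the averaged variables is bounded by a power of $\Sigma_{B}$, where
$B$ contains one of the other variables. So (\ref{new}) gives
\[
F^{(i)}=\OO_{j}(1),\qquad F^{(i)}-F^{(0)}=\OO_{j}(1/L).
\]

Now consider a kernel $g$ of degree $k$ of a polynomial which is $\OO_{j}(1)$.
Group the $k$-tuples of descendants according to their distinct ancestors
$a_{1},\dots,a_{q}$ in $\omega$. The expected sum of $|g|$ over a group is at most
$C\sum_{B}\prod_{s}h_{s}(B)$, where $h_{s}$ is associated with $a_{s}$ as in
lemma \ref{vis}. For $q=1$ this is at most $CL^{2}e^{Cu_{a_{1}}}$. For $q\geq2$
it is at most $CLe^{C\sum u_{a_{s}}}$, by the Cauchy--Schwarz inequality.
Estimating each tuple separately, we also have the bound
$CL^{2k}\exp(C\sum u_{a_{s}}-c\diam(x_{a_{s}})/\ell_{i})$. A geometric mean of
the last two bounds shows that the terms with $q\geq2$ are $\OO_{i}(L^{3/2})$.
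This proves the first assertion, and shows that $F^{(i)}-F^{(0)}$ contributes
$\OO_{i}(L)$.

It remains to study, for a translation invariant kernel $g$ of $F^{(0)}$, the
expected sum $\bar{g}(a)$ of $g$ over the $k$-tuples of descendants
$b_{0},\dots,b_{K-1}$ of one bond $a$. Call the difference of the extreme
indices of a tuple its span, and fix an integer $1\leq S\leq K$.

The tuples of span larger than $S$ contribute at most
$C\sum_{n'-n>S}e_{nn'}\Xi_{nn'}$, where
\[
e_{nn'}=e^{-c|x_{b_{n}}-x_{b_{n'}}|/\ell_{j}},\qquad
\Xi_{nn'}=e^{C(u_{b_{n}}+u_{b_{n'}})}\,\Sigma_{B_{n}}^{k-2},
\]
and $B_{n}$ is the cube of $b_{n}$. Lemma \ref{vis} gives
$\E_{a}\sum e_{nn'}\Xi_{nn'}^{2}\leq CKe^{Cu_{a}}$. The Gaussian bound used in its
proof gives
\[
\E_{a}\sum_{n'-n>S}e_{nn'}\leq C\sum_{S<s<K}(K-s)(s^{-3/2}+(K-s)^{-3/2})
\leq CKS^{-1/2}.
\]
So the expected contribution is at most $Ce^{Cu_{a}}KS^{-1/4}$.

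Consider next the sum over the tuples with least index $n$ and span at most $S$.
Its $L^{2}$ norm is at most $CS^{k-1}e^{Cu_{a}}$. Except for the last $S+1$ values
of $n$, it is a fixed function of $S+1$ consecutive increments of the bridge.
Let $m_{S}$ be the mean of this function for the increments of a free Brownian
motion, for which the same $L^{2}$ bound holds. Given their sum, the increments
have the same law in both cases. Comparing the two Gaussian laws of the sum, we
see that the total variation distance is at most $C(1+u_{a})\sqrt{S/K}$.
Altogether,
\[
|\bar{g}(a)/K-m_{S}|\leq Ce^{Cu_{a}}\big(S^{-1/4}+S^{k}(S/K)^{1/4}\big).
\]
Take $S=\lfloor K^{1/(8k)}\rfloor$. Apply the same estimate, with the same $S$, to
the bond $a_{0}=(0,0,1)$ of generation $0$, which has $2^{j}\geq K/2$ descendants.
It shows that $m_{S}$ can be replaced by $2^{-j}\bar{g}(a_{0})$, which is bounded
and independent of $i$. As $|K-t_{a}/\tau_{j}|\leq1$, the lemma follows by summing
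over $k$.
\end{proof}

\subsection{First order}

Let $j\leq J$ and $V_{j}(\omega)=\E_{\omega}V$. Set
$\rho_{b}=\E\,\widehat{\gamma}_{b}*\eta_{\eps}$ and $q_{v}=w*p_{v}$. Expanding the
square,
\begin{equation}
V_{j}(\omega)=V_{j}(\emptyset)+\sum_{b}s(b)+\frac12\sum_{b\neq b'}I(b,b'),\qquad
I(b,b')=\int\rho_{b}\rho_{b'}, \label{first}
\end{equation}
where, for $b=(x,y,t)$,
\[
s(b)=\int_{0}^{t}(t-v)\,q_{v(1-v/t)}(vy/t)\,dv
-t\int_{0}^{\infty}e^{-v}q_{v}(0)\,dv-t\bar{\rho}_{j}.
\]
For $v\leq2$ we have $q_{v}\leq Cv^{-3/2}$ and
$|\partial_{v}q_{v}|+|\nabla^{2}q_{v}|\leq Cv^{-5/2}$, and $\nabla q_{v}(0)=0$.
Hence for $v\leq t/2$ the two integrands, factor $t$ included, differ by at most
$C(1+u_{b}^{2})v^{-1/2}$. The range $v>t/2$ contributes $O(\sqrt{t})$ to each term.

Since $\|p_{v}\|_{2}\leq Cv^{-3/4}$, Minkowski's inequality gives
$\|\rho_{b}\|_{2}\leq C\ell_{j}^{1/2}$. In the same way
$\|e^{|\cdot-x_{b}|/\ell_{j}}\rho_{b}\|_{2}\leq C\ell_{j}^{1/2}e^{u_{b}}$.
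Therefore
\begin{equation}
\begin{gathered}
|s(b)|\leq C\ell_{j}(1+u_{b}^{2}),\\
0\leq I(b,b')\leq C\ell_{j}\min\big(1,e^{u_{b}+u_{b'}-|x_{b}-x_{b'}|/\ell_{j}}\big).
\end{gathered}
\label{sI}
\end{equation}
In particular $V_{j}=\OO_{j}(\ell_{j})$. By dominated convergence it converges,
and its limit does not depend on $\eta$.

\subsection{Second order}

For $\omega$ of generation $j$, let $\Gamma_{j}(\omega)$ be
$\frac12\Var_{\omega}V_{j+1}(\omega_{j+1})$ if $j<J$, and $\frac12\Var_{\omega}V$
if $j=J$. It is translation invariant, and it is $\OO_{j}(\ell_{j}^{2})$ by lemma
\ref{cum}. Set $m_{j}=m(\Gamma_{j}/\tau_{j})$ and
$\beta_{\eps}'=\sum_{j=0}^{J}m_{j}$. For $\omega$ of generation $i\leq J$, we have
$\frac12\Var_{\omega}V=\sum_{j=i}^{J}\E_{\omega}\Gamma_{j}(\omega_{j})$. So by lemma
\ref{pow},
\begin{equation}
\beta_{\eps}'T(\omega)-\frac12\Var_{\omega}V=\sum_{j<i}m_{j}T(\omega)
+\sum_{j=i}^{J}\OO_{i}\big(\ell_{i}^{2}(\ell_{j}/\ell_{i})^{\delta}\big)
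=\OO_{i}((1+i)\ell_{i}^{2}). \label{second}
\end{equation}
For fixed $j$, each term converges to a limit independent of $\eta$. By the
geometric bound, the same is true of the sum.

\begin{lemma}
\label{log}$\beta_{\eps}'-\beta_{\eps}$ has a finite limit.
\end{lemma}

\begin{proof}
Let $\gamma$ be an independent Brownian path, started uniformly and stopped at
an exponential time $\zeta$ of mean $1$. Let $V^{\gamma}$ be obtained from $V$ by
adding $\widehat{\gamma}$ to $\Lt$:
\[
V^{\gamma}-V=s_{\gamma}+\langle\Lt,w*\widehat{\gamma}\rangle,\qquad
s_{\gamma}=\tfrac12\langle\widehat{\gamma},w*\widehat{\gamma}\rangle-\sigma\zeta.
\]
We compute $\Delta=\frac12\E((V^{\gamma})^{2}-V^{2})$ in two ways.

First condition on $\zeta$. If $\zeta<\tau_{J}$, (\ref{mom}) gives
$\|V\|_{2}\leq C\eps^{-2}$ and $\|V^{\gamma}-V\|_{2}\leq C\eps$. So this event
contributes $O(\eps)$ to $\Delta-\beta_{\eps}'\E\zeta$. Otherwise, let $j\geq0$ be the
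least integer with $\tau_{j}\leq\zeta$, and let $\omega^{\gamma}$ consist of the bonds
of $\gamma$ of generation $j$. Then
\[
\tfrac12\E((V^{\gamma})^{2}-V^{2}|\zeta)-\beta_{\eps}'\zeta
=\E(F(\omega_{j}+\omega^{\gamma})-F(\omega_{j})|\zeta),
\]
where $F$ is $\frac12V_{j}^{2}$ minus the polynomial (\ref{second}) of generation $j$.
The right side converges for each $\zeta$. (The constant term of $V_{j}$ converges
since $\E V_{j}(\omega_{j})=0$.) By the moment bounds on $\Sigma_{B}$, we have
$\|V_{j}(\omega_{j})\|_{2}\leq C\ell_{j}^{-2}$, and adding $\omega^{\gamma}$ changes a
polynomial $\OO_{j}(\theta)$ by at most $C\theta(1+\zeta)^{C}$ in $L^{2}$. The right
side is thus bounded by $C\zeta^{-1/2}(1+\zeta)^{C}$. Hence $\Delta-\beta_{\eps}'$
converges.

Secondly, set $G_{2}=G*G$. We have $\E\widehat{\gamma}(dx)=dx$ and
$\E\widehat{\gamma}(dx)\widehat{\gamma}(dy)=2G(x-y)\,dxdy$. With (\ref{mom}), we find
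that $\Delta$ is the sum of the three terms
\begin{align*}
\E(V\langle\Lt,1\rangle)&=\alpha\int wG\,(G_{2}-G_{2}(0)),\\
\tfrac12\E\langle\Lt,w*\widehat{\gamma}\rangle^{2}&=\alpha\int G\,(w*w*G^{2}),\\
\tfrac12\E s_{\gamma}^{2}&=\int G\,(w*G)^{2}+\int wG\,(w*G_{2}-w*G_{2}(0)).
\end{align*}
For the last line, two pairs of times are disjoint, crossing or nested, which
gives $\sigma^{2}$, $\int G(w*G)^{2}$ and $\int wG\,(w*G_{2})$. The terms containing
$\sigma\zeta$ give $-\sigma(2\sigma+w*G_{2}(0))+\sigma^{2}$.

As $G_{2}(z)=G_{2}(0)-\frac{|z|}{2\pi}+O(|z|^{2})$, the two integrals containing
$G_{2}$ converge by scaling. Write $G$ as a bounded function plus $G_{0}$, where
$G_{0}$ is $\frac{1}{2\pi|z|}$ times a smooth cutoff. In the other two integrals,
the terms containing the bounded function converge by domination. Both
$w*w*G_{0}^{2}$ and $(w*G_{0})^{2}$ are $G_{0}^{2}+O(\eps^{2}|z|^{-4})$ for $|z|>8\eps$.
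After rescaling by $\eps$, we see that each of these integrals differs by a
convergent quantity from $\int_{|z|>\eps}G_{0}^{3}$. The latter is
$\frac{1}{2\pi^{2}}\log\frac1\eps$ plus a constant. So $\Delta-\beta_{\eps}$ converges.
\end{proof}

\subsection{The effective potential}

Set $W_{\infty}^{1}=\lambda V$, $W_{\infty}^{2}=H-\lambda V$ and $W_{\infty}^{3}=0$.
For $\omega$ of generation $j\leq J$, let $W_{j}^{p}(\omega)$ be the coefficient of
$z^{p}$ in the formal series
$-\log\E_{\omega}\exp(-zW_{\infty}^{1}-z^{2}W_{\infty}^{2})$. By the Markov property,
for $i<j\leq J$ and also for $j=\infty$,
\begin{equation}
\begin{gathered}
W_{i}^{1}=\E_{\omega}W_{j}^{1},\qquad
W_{i}^{2}=\E_{\omega}W_{j}^{2}-\tfrac12\kappa_{\omega}(W_{j}^{1},W_{j}^{1}),\\
W_{i}^{3}=\E_{\omega}W_{j}^{3}-\kappa_{\omega}(W_{j}^{1},W_{j}^{2})
+\tfrac16\kappa_{\omega}(W_{j}^{1},W_{j}^{1},W_{j}^{1}).
\end{gathered}
\label{rec}
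\end{equation}

\begin{proposition}
\label{pert}For $p=1,2,3$ and $j\leq J$, $W_{j}^{p}=\OO_{j}((1+j)\ell_{j}^{p})$.
These polynomials converge. Their limits depend on $\eta$ and $f$ only through
$f+\lambda^{2}\lim(\beta_{\eps}-\beta_{\eps}')$.
\end{proposition}

\begin{proof}
We have $W_{j}^{1}=\lambda V_{j}=\OO_{j}(\ell_{j})$. Up to a constant, $W_{j}^{2}$ is
$\lambda^{2}$ times (\ref{second}), plus
$\sum_{b}\int(f+\lambda^{2}(\beta_{\eps}-\beta_{\eps}'))\rho_{b}$, so lemma \ref{log}
applies. For $p=3$, use (\ref{rec}) between $j$ and $j+1$, or between $J$ and
$\infty$. By lemma \ref{cum} the cumulant terms are $\OO_{j}((1+j)\ell_{j}^{3})$. By
lemma \ref{pow} their contribution to $W_{i}^{3}$ is
$\OO_{i}((1+j)\ell_{j}\ell_{i}^{2})$. We sum over $j\geq i$, and convergence follows as
for (\ref{second}).
\end{proof}

\section{Bounded potentials}

\subsection{Levels and crowded cubes}

We call the generation $2n^{3}$ \emph{level $n$}. We write $\Omega_{n}$,
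$\mathcal{G}_{n}$, $\W_{n}^{p}$ for the corresponding $\omega_{j}$, $\mathcal{F}_{j}$,
$W_{j}^{p}$, and $\W_{n}=\sum_{p=1}^{3}\W_{n}^{p}$. The cubes of level $n$ have side
$r_{n}$, where
\[
r_{n}=2^{-n^{3}},\qquad A_{n}=2^{4n^{2}},\qquad M_{n}=2^{-n}A_{n}^{2}r_{n}.
\]
Define $N$ by $r_{N+1}<\eps\leq r_{N}$. We consider $n_{0}\leq n\leq N$, where $n_{0}$
is a large constant, and abbreviate
\[
r=r_{n},\qquad r'=r_{n+1},\qquad L=r/r'=2^{3n^{2}+3n+1}.
\]
The letter $\Lambda$ stands for any quantity bounded by $e^{Cn^{2}}$. Thus $\Lambda$
is negligible compared to any positive power of $1/r$, and any such power is
negligible compared to $e^{cn^{4}}$.

A bond of level $n$ is \emph{short} if $u_{b}\leq n^{2}$, and \emph{long} otherwise.
A cube of level $n$ is \emph{crowded} if it contains more than $A_{n}$ short bonds.
Let $\crw(\omega)$ be the number of crowded cubes. Let $\omega^{\circ}$ consist of the
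short bonds of $\omega$ in the other cubes. We call $\omega$ \emph{good} if
$\omega=\omega^{\circ}$.

Let $\overline{\W}_{n}^{p}$ and $\overline{\W}_{n}$ be obtained by setting the kernels
to zero on tuples of diameter larger than $n^{4}r$. By proposition \ref{pert}, this
causes an error of at most $e^{-cn^{4}}$ on good configurations. Our bounded potential
is
\[
U_{n}(\omega)=\overline{\W}_{n}(\omega^{\circ})+M_{n}\crw(\omega).
\]
Assign each tuple to the cube of its first bond. Then
$\overline{\W}_{n}^{p}(\omega^{\circ})$ is a constant plus one term for each cube. This
term is bounded by $\Lambda r^{p}$ and depends only on the bonds within $Cn^{4}r$ of the
cube. The same holds for $U_{n}$, with the bound $\Lambda r$.

After the last level $N$ we return to the paths themselves. Up to a constant,
$H=\int h_{x}(X(x))\,dx$, where $h_{x}(u)=\frac\lambda2u^{2}+a(x)u$ and $|a|\leq C/\eps$.
We define $U_{N+1}\leq H$ by replacing $h_{x}$ with
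\[
\min(h_{x},M_{*}),\qquad M_{*}=2^{30N^{2}}r_{N}^{-2}.
\]
For $n=N$ this function of $u$ is bounded by $\Lambda r^{-2}$, and has Lipschitz
constant at most $\Lambda/r$.

\subsection{Regular families}

Let $\omega$ be a configuration of level $n$. Under $\PP_{\omega}$ the randomness
splits into independent \emph{families}, each attached to a cube of level $n$. There
is one family for each bond of $\omega$. There is also one for each cube, formed by
the loops shorter than $r^{2}$ which are based in it. The \emph{outcome} of a family is
the list of its descendants of level $n+1$, path by path, if $n<N$. It is the list of
its paths if $n=N$. A point is \emph{near} a family if it is within $3n^{2}r$ of its
cube.

For $n=N$ we write $X=\sum_{\varphi}X_{\varphi}-\bar{X}$, with one term for each family
$\varphi$. For a bond, $X_{\varphi}=\widehat{\gamma}_{b}*\eta_{\eps}$. For a family of
loops, $X_{\varphi}$ is the compensated sum of the $\widehat{l}*\eta_{\eps}$ over the
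loops which stay near it, plus the ordinary sum over the others. The function $\bar{X}$
is deterministic, and
$0\leq\bar{X}\leq C/r+C\int_{0}^{r^{2}}t^{-3/2}e^{-cr^{2}/t}dt\leq C'/r$.

The family of a long bond is declared irregular. Any other family is \emph{regular}
under the following conditions.
\begin{itemize}
\item[-] If $n<N$: its descendants are short, they start near it, and at most $n^{4}$ of
them lie in any cube of level $n+1$.
\item[-] If $n=N$: its paths stay near it and, for a family of loops,
$\sup|X_{\varphi}|\leq n^{4}/\eps$.
\end{itemize}
Consider a set of regular families including at most $A_{n}$ bonds from each cube.
\begin{equation}
\begin{aligned}
&\text{If $n<N$, they put at most $Cn^{10}A_{n}<A_{n+1}$ bonds in each cube of level
$n+1$.}\\
&\text{If $n=N$, the sum of their $|X_{\varphi}|$ is at most
$Cn^{10}A_{n}L^{3}/r=o(\sqrt{M_{*}})$.}
\end{aligned}
\label{reg}
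\end{equation}
In particular, if $\omega$ is good and all families are regular, then $\Omega_{n+1}$ is
good when $n<N$, and $U_{N+1}=H$ when $n=N$.

Set $D_{\varphi}=0$ if $\varphi$ is regular. Otherwise let $D_{\varphi}$ be one plus the
number of its descendants if $n<N$, and $1+r^{-2}\int|X_{\varphi}|$ if $n=N$. For the
family of a bond, $D_{\varphi}\leq\Lambda$. Set $D_{n}=\sum_{\varphi}D_{\varphi}$.

\begin{lemma}
\label{irr}A family which is not that of a long bond is irregular with probability at
most $e^{-cn^{4}}$. Moreover, under $\PP$,
$\E\exp(\sqrt{r}D_{n})\leq1+e^{-cn^{4}}$.
\end{lemma}

\begin{proof}
The conditions of shortness and nearness fail with probability at most $e^{-cn^{4}}$, by
Gaussian tail bounds for bridges. For loops these are integrated against
$Cr^{3}t^{-5/2}dt$, over $t<r^{2}$ for nearness and over $r'^{2}\leq t<r^{2}$ for
shortness. The number of descendants in a cube of level $n+1$ has a bounded exponential
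moment. This follows from lemma \ref{vis}, together with (\ref{new}) and Poisson's
exponential formula in the case of loops. A union bound settles the case $n<N$.

For $n=N$, let $X_{\varphi}^{0}$ be the compensated part of $X_{\varphi}$. By (\ref{mom}),
for each multi-index $k\in\{0,1\}^{3}$, the variable
$\eps^{1+|k|}\partial^{k}X_{\varphi}^{0}(x)$ has a bounded exponential moment. The
supremum of $\eps|X_{\varphi}^{0}|$ on a cube of side $\eps$ is bounded by the sum of the
averages of their absolute values. So it also has a bounded exponential moment, and a
union bound proves the first assertion.

For a family of loops, $\E e^{2\sqrt{r}D_{\varphi}}\leq C$. Indeed, if $n<N$, the number
of descendants is at most $2L^{2}$ times a Poisson variable of mean at most $CL^{3}$. If
$n=N$, we apply Jensen's inequality to $X_{\varphi}^{0}$, whose support has volume at
most $Cn^{6}r^{3}$. Each other loop adds at most $1$ to $D_{\varphi}$, and their number is
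Poisson with mean less than $1$. By the Cauchy--Schwarz inequality, every family in the
first assertion satisfies $\E e^{\sqrt{r}D_{\varphi}}\leq1+\theta$, where
$\theta=e^{-cn^{4}}$ and $c$ is small. Hence
\[
\E(e^{\sqrt{r}D_{n}}|\mathcal{G}_{n})\leq
\exp\big(\#\{\text{long bonds of }\Omega_{n}\}+\theta|\Omega_{n}|+\theta r^{-3}\big).
\]

Consider a loop of duration $t$ with $K\leq t/r^{2}$ bonds, of which $K'$ are long. Under
$\PP_{t}^{x,x}$, the first $K-1$ displacements have a density at most $Cr^{-3}$ with
respect to those of free Brownian motion. The event that the last bond is long has mass
at most $Cr^{-3}\theta$. Therefore
\[
\PP_{t}^{x,x}(e^{K'+\theta K}-1)\leq Cr^{-3}(e^{2\theta t/r^{2}}-1).
\]
The integral of the right side against $e^{-t}dt/t$ is at most $C\theta r^{-5}$. We
conclude by Poisson's exponential formula.
\end{proof}

Let $U_{n+1}'$ be the value of $U_{n+1}$ when the irregular families are deleted. By the
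local bounds on $U_{n+1}$, or the Lipschitz bound if $n=N$,
\begin{equation}
|U_{n+1}-U_{n+1}'|\leq\Lambda rD_{n}. \label{del}
\end{equation}
Moreover, whatever $\omega$ may be,
\begin{equation}
U_{n+1}'=\text{constant}+\sum_{B}Y_{B},\qquad|Y_{B}|\leq\Lambda r. \label{loc}
\end{equation}
Here $B$ runs over the $r^{-3}$ cubes of level $n$, and $Y_{B}$ depends only on the
families attached within $Cn^{4}r$ of $B$.

\subsection{From one level to the next}

Set $\Phi_{n}(\omega)=-\log\E_{\omega}e^{-U_{n+1}'}$.

\begin{proposition}
\label{step}For $n_{0}\leq n\leq N$, we have $\Phi_{n}\geq U_{n}-\Lambda r$ on all
configurations, and $|\Phi_{n}-U_{n}|\leq\Lambda r$ on good ones.
\end{proposition}

\begin{proof}
We use the following bound (\cite{FMN}, chapter 9). If $P$ random variables are bounded
by $A$ and have a dependency graph of degree less than $d$, then the $k$-th cumulant of
their sum is at most $2^{k-1}k^{k-2}Pd^{k-1}A^{k}$ in absolute value. By (\ref{loc}),
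the cumulants $\kappa_{k}$ of $U_{n+1}'$ satisfy
$|\kappa_{k}|/k!\leq r^{-3}(\Lambda r)^{k}$ for $k\geq2$. The cumulant series thus has a
radius of convergence larger than $1$, and for every $\omega$
\begin{equation}
\Phi_{n}(\omega)=\kappa_{1}-\tfrac12\kappa_{2}+\tfrac16\kappa_{3}+O(\Lambda r).
\label{exp}
\end{equation}

\emph{Good configurations.} Write $U_{n+1}'=Y^{1}+Y^{2}+Y^{3}$ as follows. If $n<N$,
$Y^{p}$ comes from $\overline{\W}_{n+1}^{p}$, and the price of crowded cubes is included
in $Y^{1}$. If $n=N$, $Y^{1}$ is defined like $U_{N+1}'$ with $\lambda V$ in place of $H$,
and $Y^{3}=0$. Then $Y^{p}$ has the form (\ref{loc}) with terms bounded by
$\Lambda r^{p}$. To see this for $n=N$ and $p=2$, note that both integrands equal $M_{*}$
unless $|u|\leq C\sqrt{M_{*}}$, so that they differ by at most $C|\log\eps|\sqrt{M_{*}}$.

By locality, a joint cumulant of $Y^{p_{1}},\dots,Y^{p_{k}}$, with $k=2$ or $3$, is
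$O(\Lambda r^{p_{1}+\dots+p_{k}-3})$. In (\ref{exp}) we can therefore discard those with
$\sum p_{s}\geq4$.

If $\omega$ is good, there are at most $\Lambda r^{-3}$ families. So they are all regular
outside an event of probability $e^{-cn^{4}}$. When they are, (\ref{reg}) shows that
$Y^{p}$ is within $e^{-cn^{4}}$ of $\W_{n+1}^{p}$, or equals $W_{\infty}^{p}$ if $n=N$.
After subtraction of their common constant term, these variables have $L^{6}$ norms at
most $r^{-C}$. Hence we can replace one by the other in the remaining cumulants. By
(\ref{rec}), the result is $\Phi_{n}(\omega)=\W_{n}(\omega)+O(\Lambda r)$. This is the
second assertion.

\emph{General configurations.} Since $\omega^{\circ}$ is good, it is enough to show that
\[
\Phi_{n}(\omega)\geq\Phi_{n}(\omega^{\circ})+M_{n}\crw(\omega)-\Lambda r.
\]
Long bonds play no role in $U_{n+1}'$. Couple $\PP_{\omega}$ and $\PP_{\omega^{\circ}}$ by
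giving the same outcomes to their common families. Let $\Theta$ be the value of
$U_{n+1}'$ for $\omega$ minus its value for $\omega^{\circ}$. The terms $Y_{B}$ differ
only within $Cn^{4}r$ of a crowded cube. So $\kappa_{2}$ and $\kappa_{3}$ change by at most
$\Lambda r^{2}\crw(\omega)$. We will prove that
\begin{equation}
\E\Theta\geq(cn^{-12}A_{n}^{2}-Cn^{26}L^{2})\,r\crw(\omega). \label{gain}
\end{equation}
For large $n$ this is at least $2M_{n}\crw(\omega)$, and (\ref{exp}) concludes.

To prove (\ref{gain}), select $A_{n}$ short bonds in each crowded cube. Each of their
families is regular with probability at least $\frac12$.

\emph{The case $n<N$.} Let $\xi$ be the descendants of the regular families of
$\omega^{\circ}$, families of loops included. Let $\xi'$ be the descendants of the other
regular families. For a cube $B'$ of level $n+1$, let $m_{B'}$ be the number of bonds of
$\xi'$ in it. By (\ref{reg}), $\xi$ is good, so
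\[
\Theta=\overline{\W}_{n+1}((\xi+\xi')^{\circ})-\overline{\W}_{n+1}(\xi)
+M_{n+1}\crw(\xi+\xi').
\]
The terms of orders two and three contribute $O(\Lambda r^{2}\crw(\omega))$. For the first
order, given by (\ref{first}), we pass from $\xi$ to $(\xi+\xi')^{\circ}$ in two stages.

First we delete the bonds of $\xi$ in the cubes which are crowded for $\xi+\xi'$. By
(\ref{sI}) and (\ref{reg}), the loss for each such cube is at most $Cn^{32}A_{n}^{2}r'$.
This is less than $\frac12M_{n+1}$, because $M_{n+1}\geq2^{15n}A_{n}^{2}r'$.

Then we add the bonds of $\xi'$ in the other cubes. Since $I\geq0$, we keep only the new
pairs formed by two bonds of $\xi'$ in the same cube. For a short bond, $\rho_{b}$ has
mass at least $r'^{2}/2$ within $Cn^{2}r'$ of its cube. So $m$ short bonds in one cube
satisfy
\[
\sum_{b,b'}I(b,b')=\int\Big(\sum_{b}\rho_{b}\Big)^{2}\geq cn^{-6}m^{2}r'.
\]
The diagonal terms and the terms $s(b)$ cost at most $Cn^{4}mr'$. Absorbing this cost in
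half of the quadratic term, we obtain
\[
\Theta\geq\sum_{B':\,m_{B'}>0}
\Big(\min\big(\tfrac12M_{n+1},\,cn^{-6}m_{B'}^{2}r'\big)-Cn^{14}r'\Big)
-\Lambda r^{2}\crw(\omega).
\]
The sum has at most $Cn^{6}L^{3}\crw(\omega)$ terms. Let $m_{B'}^{*}\leq m_{B'}$ count only
the descendants of the selected bonds. By (\ref{reg}), $m_{B'}^{*}\leq Cn^{10}A_{n}$, so
the minimum is at least $cn^{-6}(m_{B'}^{*})^{2}r'$. Finally
$\E\sum m_{B'}^{*}\geq\frac12A_{n}L^{2}\crw(\omega)$, and the Cauchy--Schwarz inequality
gives
\[
\E\sum(m_{B'}^{*})^{2}\geq cn^{-6}A_{n}^{2}L\crw(\omega).
\]
As $Lr'=r$, we get (\ref{gain}).

\emph{The case $n=N$.} After deletion of the irregular families, let $X^{\circ}$ and
$X^{\circ}+X'$ be the fields associated with $\omega^{\circ}$ and $\omega$. Let $X^{*}$ be
the part of $X'$ due to the selected bonds. Then $0\leq X^{*}\leq X'$, the support of $X'$
has volume at most $Cn^{6}r^{3}\crw(\omega)$, and $X^{\circ}\geq-Cn^{10}/\eps$. Therefore
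\begin{align*}
h_{x}(X^{\circ}+X')&\geq h_{x}(X^{\circ})+\tfrac\lambda2X'^{2}-Cn^{10}\eps^{-1}X'\\
&\geq h_{x}(X^{\circ})+\tfrac\lambda4(X^{*})^{2}-Cn^{20}\eps^{-2}1_{\{X'>0\}}.
\end{align*}
By (\ref{reg}), $h_{x}(X^{\circ})+\frac\lambda4(X^{*})^{2}\leq M_{*}$. So the inequality
between the extreme members survives the truncation of $h_{x}$. Since
$\E\int X^{*}\geq\frac12A_{n}r^{2}\crw(\omega)$, we have
$\E\int(X^{*})^{2}\geq cn^{-6}A_{n}^{2}r\crw(\omega)$. Integrating in $x$ and using
$\eps\geq r/L$, we get (\ref{gain}) again.
\end{proof}

\section{Convergence}

\subsection{An auxiliary measure}

Define a probability, depending on $\eps$, by
\[
\Q=\prod_{n=n_{0}}^{N}\exp(\Phi_{n}(\Omega_{n})-U_{n+1}')\cdot\PP.
\]
The $n$-th factor has conditional mean $1$ given $\mathcal{G}_{n}$. Call a variable
\emph{additive} if it has the form $\Psi=\sum_{n=n_{0}}^{N}\sum_{\varphi}g_{n}(\varphi)$,
where $g_{n}(\varphi)\geq0$ is a function of the bond or cube defining the family
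$\varphi$, and of its outcome.

\begin{lemma}
\label{dom}If $\Psi$ is additive, $\Q(\Psi^{k})\leq2^{k}\E\Psi^{k}$ for all integers
$k\geq1$. In particular $\Q(e^{\Psi})\leq\E e^{2\Psi}$.
\end{lemma}

\begin{proof}
By (\ref{loc}), changing the outcome of one family changes $U_{n+1}'$ by at most
$\Lambda r_{n}$. So given $\mathcal{G}_{n}$, the joint law of any $k$ outcomes under $\Q$ is
at most $e^{k\Lambda r_{n}}$ times their law under $\PP$.

Label the families genealogically, starting from the bonds of $\Omega_{n_{0}}$ and from the
cubes of all levels. Expand $\Psi^{k}$ as a sum over $k$-tuples of labels, an absent label
contributing zero. Each term is a nonnegative function of $\Omega_{n_{0}}$ and of the
outcomes of the $k$ families and of their ancestors. There are at most $k$ of these at each
level. Integrate from level $N$ down to level $n_{0}$, replacing at each step the law under
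$\Q$ by the law under $\PP$. Under $\PP$, the law of an outcome depends only on the bond or
cube defining the family, and this bond is part of the outcome of its parent. So the form
of the term is preserved. The total factor is
$\prod_{n\geq n_{0}}e^{k\Lambda r_{n}}\leq2^{k}$.
\end{proof}

Let $\mathcal{E}_{n}$ be the event that $\Omega_{n}$ is good and $D_{m}=0$ for
$n\leq m\leq N$. Then
\begin{equation}
\lim_{n\to\infty}\ \sup_{\eps\leq r_{n}}\Q(\mathcal{E}_{n}^{c})=0. \label{good}
\end{equation}
Indeed, fix a large $m$. By lemmas \ref{irr} and \ref{dom}, with $\Q$-probability close to
$1$ all families of levels $m,\dots,N$ are regular. The bonds of these levels are then
short. The largest number $K_{n}$ of bonds in a cube of level $n$ satisfies
$K_{n+1}\leq Cn^{10}(K_{n}+1)$, so $K_{n}\leq C^{n}(n!)^{10}(|\Omega_{m}|+1)$. As
$\Q(|\Omega_{m}|)\leq2\E|\Omega_{m}|$ and $C^{n}(n!)^{10}=o(A_{n})$, (\ref{good}) follows.

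\subsection{Proof of theorem \ref{three}}

Subtract the number $z_{\eps}(f)=\W_{n_{0}}(\emptyset)$ from $H$, and therefore from all the
$\W_{n}$, $U_{n}$, $U_{n}'$ and $\Phi_{n}$. This changes neither $\nu_{\eps}^{f}$ nor $\Q$.
For fixed $n$, the constant $\W_{n}(\emptyset)$ is now bounded and convergent. This follows
from proposition \ref{pert} and from (\ref{rec}), taken between levels $n_{0}$ and $n$ at
$\omega=\emptyset$. So $U_{n}$ is bounded uniformly in $\eps\leq r_{n}$, and converges
pointwise as $\eps\to0$.

For $n_{0}\leq n\leq N+1$ set
\[
R_{n}=U_{n_{0}}+\sum_{m=n_{0}}^{n-1}\big[(\Phi_{m}-U_{m})+(U_{m+1}-U_{m+1}')\big],\qquad
R=R_{N+1}+H-U_{N+1}.
\]
Then $e^{-H}\PP=e^{-R}\Q$, and for $n\leq N$, $e^{-U_{n}}\PP=e^{-R_{n}}\Q$ on
$\mathcal{G}_{n}$. By proposition \ref{step} and (\ref{del}), $R$ and all the $R_{n}$ are
bounded below by $-C-\frac14\sum_{m}2^{-m}\sqrt{r_{m}}D_{m}$. Lemma \ref{dom}, convexity and
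lemma \ref{irr} give
\begin{equation}
\Q(e^{-2R})+\Q(e^{-2R_{n}})\leq C\,\E\exp\Big(\sum_{m}2^{-m}\sqrt{r_{m}}D_{m}\Big)\leq C'.
\label{ui}
\end{equation}
On $\mathcal{E}_{n}$, the configurations $\Omega_{n},\dots,\Omega_{N}$ are good and
$H=U_{N+1}$. So $|R-R_{n}|\leq\sum_{m\geq n}\sqrt{r_{m}}$ there. With (\ref{good}) and
(\ref{ui}), we find that
\begin{equation}
\E\big|\E(e^{-H}|\mathcal{G}_{n})-e^{-U_{n}(\Omega_{n})}\big|\leq\Q(|e^{-R}-e^{-R_{n}}|)
\longrightarrow0 \label{cau}
\end{equation}
as $n\to\infty$, uniformly in $\eps\leq r_{n}$. Fix one $n$ for which
$\Q(\mathcal{E}_{n})\geq\frac12$. As $R_{n}$ is bounded uniformly in $\eps$, we get
$\E e^{-H}\geq c$. By (\ref{ui}), for small $\eps$ and any event $E$,
\begin{equation}
\nu_{\eps}^{f}(E)\leq C\,\Q(E)^{1/2}. \label{ac}
\end{equation}

\medskip\noindent\textbf{Assertion a).} For fixed $n$, $e^{-U_{n}(\Omega_{n})}$ converges in
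$L^{1}(\PP)$. By (\ref{cau}), $\E(e^{-H}|\mathcal{F}_{j})$ is Cauchy in $L^{1}(\PP)$ for
every $j$. Hence $\E e^{-H}$ has a positive limit, and $\nu_{\eps}^{f}$ converges in total
variation on $\mathcal{F}_{j}$. The limits are consistent, so they define a law for the
bonds of all generations. By proposition \ref{pert} and (\ref{cau}), it depends on $\eta$
only through a constant added to $f$.

For $j>2n_{0}^{3}$, the number of bonds of generation $j$ with $|y_{b}|>2^{-j/4}$ is
additive. Its mean under $\PP$ is at most $C\exp(-c2^{j/2})$. By lemma \ref{dom} and
(\ref{ac}), the $\nu_{\eps}^{f}$-probability that there is such a bond in some generation
$j\geq j_{1}$ tends to $0$ as $j_{1}\to\infty$, uniformly in $\eps$. The same bound holds for
the limit law. When there is no such bond, the polygonal interpolations of each loop
converge uniformly, at the rate $C2^{-j/4}$. This defines $\nu^{f}$ on continuous loops and
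gives the convergence in law.

\medskip\noindent\textbf{Assertion b).} We have shown that $e^{z_{\eps}(f)}Z_{\eps}(f)$ has a
positive limit. Use the same $n_{0}$ for $f$ and for $0$, and set $j=2n_{0}^{3}$. With
$F(\omega)=\kappa_{\omega}(V,\int fX)$,
\[
z_{\eps}(f)-z_{\eps}(0)=-\bar{\rho}_{j}\int f-\lambda F(\emptyset).
\]
The polynomial $\lambda F$ is a difference of two polynomials $W_{j}^{3}$, so
$\E F(\omega_{j})-F(\emptyset)$ converges. Moreover, by translation invariance,
\[
\E F(\omega_{j})=\E(V\langle\Lt,1\rangle)\int f
-\Cov\Big(V_{j}(\omega_{j}),\sum_{b\in\omega_{j}}\int f\rho_{b}\Big).
\]
The first term converges, as seen in the proof of lemma \ref{log}. The second converges by
domination. Hence $F(\emptyset)$ converges, and so does $Z_{\eps}(f)/Z_{\eps}(0)$.

\medskip\noindent\textbf{Assertion c).} Let $n<N$ and let $\omega$ be good. Let $\iota$ be the
intensity of the new bonds of generation $2(n+1)^{3}$. By (\ref{first}), the component of
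$\W_{n+1}^{1}$ in the second chaos of this Poisson process has variance
$\frac{\lambda^{2}}{2}\iint I^{2}d\iota\,d\iota$. If $y_{b}=y_{b'}=0$ and
$|x_{b}-x_{b'}|\leq r'$, then $I(b,b')\geq cr'$, and such pairs have mass at least
$cr'^{-3}$. So the variance is at least $c/r'$. By the proof of proposition \ref{step},
$\kappa_{2}\geq c/r'-\Lambda$ and $\kappa_{3}=O(\Lambda)$. The cumulant series then gives
\[
\E_{\omega}e^{(\Phi_{n}-U_{n+1}')/2}=e^{-\kappa_{2}/8+O(\Lambda)}\leq e^{-c/r'}.
\]
Let $E\in\mathcal{G}_{n+1}$ be the event that $\Omega_{n}$ is good and
$U_{n+1}'\leq\Phi_{n}$. The last inequality shows that
\[
\PP(E)\leq e^{-c/r'},\qquad\Q(E^{c})\leq\Q(\mathcal{E}_{n}^{c})+e^{-c/r'}.
\]
By (\ref{good}) and (\ref{ac}), the total variation distance between $\nu_{\eps}^{f}$ and
$\PP$ on $\mathcal{G}_{n+1}$ tends to $1$ as $n\to\infty$, uniformly in $\eps\leq r_{n+1}$.
Letting first $\eps\to0$ and then $n\to\infty$, we see that $\nu^{f}$ and $\PP$ are
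singular.\ \rule{0.5em}{0.5em}

\subsubsection*{Final remarks:}

\begin{enumerate}
\item[a)] A constant function $f$ changes the killing rate, so theorem \ref{three} allows
any real rate. Assertion b) is an effect of the repulsion: without interaction,
$\E e^{\langle\Lt,1\rangle}$ is already infinite.

\item[b)] When $2\alpha$ is an integer, $X$ has under $\nu_{\eps}^{f}$ the law of half the
smeared Wick square of a field with $2\alpha$ components, subject to a quartic interaction of
range $\eps$. In this sense $\nu^{f}$ is the loop gas of the $\phi_{3}^{4}$ theory with an
arbitrary positive number of components. We have not compared this regularization with the
lattice one.

\item[c)] The infinite volume limit is not treated here. Neither is the third power in
dimension three. Its effective coupling does not decrease like a power of the scale, so the
expansion (\ref{exp}) is no longer available.
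\end{enumerate}

\end{document}
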